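\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}
\usepackage[ruled,vlined,linesnumbered,noend]{algorithm2e}
\newtheorem{observation}{Observation}
\newtheorem{fact}{Fact}
\newcommand{\prob}{\texttt{$k$-Max-Independent-Set}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{A Polynomial-Time $\left(\frac{k+1}{3}+\epsilon\right)$-Approximation for Independent Set in $(k+1)$-Claw-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Independent Set in $(k+1)$-Claw-Free Graphs}
\institute{}
\maketitle

\begin{abstract}
We consider the maximum independent set problem in $(k+1)$-claw-free graphs, which generalizes matching in hypergraphs of rank $k$. Local search has been known since 1995 to give a ratio of $\frac{k}{2}+\epsilon$ in polynomial time. A ratio of $\frac{k+1}{3}+\epsilon$ has been known since 2013, but only in quasi-polynomial time or for the special case of hypergraph matching.

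We close this gap. For every fixed $k\ge 3$ and $\epsilon>0$, we give a deterministic polynomial-time $(\frac{k+1}{3}+\epsilon)$-approximation for all $(k+1)$-claw-free graphs. The proof combines a structure theorem, which says that these graphs are coarsely line graphs of hypergraphs of bounded rank, with a randomized batching argument. As a consequence, maximum temporal matching has a $(\frac53+\epsilon)$-approximation for every window length $\Delta$. The previous ratio was $2-\frac1\Delta$.
\end{abstract}

\section{Introduction}

Platforms that allocate vehicles, machines or radio channels must choose many requests that do not conflict. A request may conflict with a large number of others, yet accepting it often displaces only a few members of any feasible plan. A shared ride with $k$ passengers, for instance, displaces at most $k$ other rides. The conflict graphs in which every request displaces at most $k$ members of any plan are the $(k+1)$-claw-free graphs.

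The best approximation algorithms for these graphs exchange a few members of the current solution for a larger number of outsiders. Exchanges of constant size give the ratio $\frac k2+\epsilon$ \cite{HS89,Hal95}. Exchanges of logarithmic size give $\frac{k+1}{3}+\epsilon$ \cite{CGM13}, but enumerating them takes time $n^{O(\log n)}$. When the requests are sets of at most $k$ resources, coloring the resources reduces this to polynomial time \cite{Cyg13,FY14}. A general conflict graph has no resources to color. To our knowledge, it has remained open whether any ratio below $\frac k2$ is attainable there in polynomial time; see \cite{LM24} for a summary of the two bounds.

Our approach has parallels with the work of Pavone, Saberi, Schiffer and Tsao \cite{PSST20} on online hypergraph matching with delays. They divide an instance into random batches and account for each hyperedge by the probability that it falls within one batch. They also separate short hyperedges from long ones, and observe that a solution has so few long ones in a batch that these can be enumerated. Our argument concerns the exchanges of a local search. Random batching produces an exchange in which almost all interactions are short. We enumerate the constant-size part that has long interactions and find the rest by dynamic programming.

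\subsection{Contributions}

Our main result attains the quasi-polynomial-time ratio in polynomial time.

\begin{theorem}[Approximation ratio]\label{thm:main}
For every fixed $k\ge3$ and $\epsilon>0$, there is a deterministic polynomial-time $(\frac{k+1}{3}+\epsilon)$-approximation for maximum independent set in $(k+1)$-claw-free graphs.
\end{theorem}

This improves on $\frac k2+\epsilon$ for every $k\ge3$. For $k\le 2$ the problem can be solved exactly \cite{Min80,Sbi80}. The result concerns unweighted graphs, and the exponent of the running time is a large function of $k$ and $\epsilon$.

The proof has two new parts. Theorem~\ref{thm:labels} gives every vertex a bounded number of labels, so that adjacent vertices share a label and an independent set uses each label a bounded number of times. These labels stand in for the missing resources, but they also report conflicts that do not exist. Theorem~\ref{thm:batch} uses randomized batching to show that such false conflicts cost nothing in the approximation ratio.

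As an application, Corollary~\ref{cor:temporal} gives a $(\frac53+\epsilon)$-approximation for maximum temporal matching. This improves the ratio $2-\frac1\Delta$ of Mertzios et al.~\cite{MMNZZ23} for all $\Delta\ge4$ and stays bounded away from $2$ as $\Delta$ grows.

\subsection{Organization}

Section~\ref{sec:model} fixes the problem and notation, and Section~\ref{sec:related} reviews earlier results. Section~\ref{sec:structure} constructs the labels. Section~\ref{sec:approx} contains the algorithm, the batching argument and the application. Section~\ref{sec:conclusion} lists open questions. Standard tools and two supporting proofs are in the appendices.

\section{Model}\label{sec:model}

Let $G=(V,E)$ be a simple graph on $n$ vertices. We write $N[v]$ for the set consisting of $v$ and its neighbors, and $N[X]:=\bigcup_{v\in X}N[v]$. For $S\subseteq V$, let $\alpha(S)$ be the largest size of an independent subset of $S$. Logarithms are in base $2$.

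\begin{definition}[\prob{}]
The graph $G$ is $(k+1)$-claw-free if it has no induced $K_{1,k+1}$. Equivalently, $\alpha(N[v])\le k$ for every $v\in V$. The \prob{} problem asks for a largest independent set in such a graph. A $\rho$-approximation returns an independent set $A$ with $\alpha(V)\le\rho|A|$.
\end{definition}

The input is the graph alone. Throughout, $G$ is $(k+1)$-claw-free, and $k\ge 3$ and $\epsilon>0$ are constants.

\begin{definition}[Improvement]
Let $A$ be independent. For $X\subseteq V\setminus A$, put $N_A(X):=N[X]\cap A$ and $\gain(X):=|X|-|N_A(X)|$. The set $X$ is an improvement for $A$ if it is independent and $\gain(X)>0$.
\end{definition}

If $X$ is an improvement, then $(A\setminus N_A(X))\cup X$ is an independent set larger than $A$.

\section{Related Work}\label{sec:related}

Our results connect local search for packing problems, the structure of claw-free graphs, and batching methods. We take these in turn.

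Hurkens and Schrijver \cite{HS89} analyzed improvements of constant size for rank $k$ hypergraph matching, also called $k$-set packing. Halld\'orsson \cite{Hal95} treated $(k+1)$-claw-free graphs and showed that improvements of logarithmic size give a ratio of about $\frac{k+2}{3}$. Cygan, Grandoni and Mastrolilli \cite{CGM13} sharpened this to $\frac{k+1}{3}+\epsilon$. For set packing, Sviridenko and Ward \cite{SW13} used color coding \cite{AYZ95} to reach $\frac{k+2}{3}$ in polynomial time. Cygan \cite{Cyg13} reached $\frac{k+1}{3}+\epsilon$ using improvements of bounded pathwidth, and F\"urer and Yu \cite{FY14} improved the running time. These papers are the closest to ours. We reuse the peeling and counting argument of \cite{CGM13}, and our dynamic program follows \cite{SW13,Cyg13}.

For weighted $(k+1)$-claw-free graphs, Berman \cite{Ber00} obtained $\frac{k+1}{2}+\epsilon$. Neuwohner \cite{Neu21} and Thiery and Ward \cite{TW23} improved this, though not below $\frac k2$. Lee and Manurangsi \cite{LM24} proved hardness of $\frac k4-o(k)$ under the Unique Games Conjecture and randomized reductions. Finding an independent set of a given size is W[1]-hard already in $K_{1,4}$-free graphs \cite{HML14}, so color coding is not expected to extend to these graphs in full generality.

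Chudnovsky and Seymour \cite{CS05} described the structure of $K_{1,3}$-free graphs. Chudnovsky, Scott, Seymour and Spirkl \cite{CSSS20} found two large sets with no edges between them in sparse graphs that exclude an induced forest. Theorem~\ref{thm:labels} is in a similar spirit, but its proof uses neither result.

Averaging over shifted partitions is a classical technique \cite{Bak94}. Pavone et al.~\cite{PSST20} combine it with the enumeration of long hyperedges. Mertzios et al.~\cite{MMNZZ23} use shifted windows for temporal matching, and Juh\'asz and Madarasi \cite{JM26} use them to get an approximation scheme on trees.

We add two things to this literature. The first is a substitute for the ground set of a set packing instance, available in every $(k+1)$-claw-free graph. The second is a form of batching that needs no time axis: a random assignment of small clusters to batches takes the place of the random shift. No theorem of \cite{PSST20} is needed.

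\section{Structure: Labels for $(k+1)$-Claw-Free Graphs}\label{sec:structure}

The goal of this section is the following theorem. We first build a family of vertex sets, called regions, and then read the labels off from it.

\begin{theorem}[Labels]\label{thm:labels}
There is a constant $C=C(k)$ and a polynomial-time algorithm that assigns to each vertex $v$ a set $L(v)$ of at most $C$ labels, such that:
\begin{enumerate}
\item[(L1)] if $u\in N[v]$, then $L(u)\cap L(v)\ne\emptyset$;
\item[(L2)] an independent set contains at most $C$ vertices that carry any given label.
\end{enumerate}
\end{theorem}

One cannot require the vertices carrying a label to form a clique. Take the complement of a triangle-free graph of chromatic number $\chi$ and add a vertex adjacent to all others. The result has independence number $2$, but covering the edges at the new vertex takes $\chi$ cliques.

\subsection{Constructing the Regions}

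We use the constants
\[
\gamma:=\frac1{8k^3},\qquad \eta_\ell:=\Big(\frac\gamma2\Big)^{k+1-\ell}\quad(0\le\ell\le k),\qquad t:=\Big\lceil\frac2{\eta_0}\Big\rceil,
\]
\[
\delta_0:=0,\qquad \delta_{\ell+1}:=\frac{2k^2}{R}+\frac{8k}{\gamma}\,\delta_\ell\quad(0\le \ell\le k).
\]
Each $\delta_\ell$ is a multiple of $1/R$, so we can fix an integer $R=R(k)$ with $\delta_{k+1}<1$.

Regions will be defined by probability distributions on $V$. Call a distribution $\mu$ \emph{cohesive} if $\mu(N[y])\ge\frac1{2k}$ for every $y$ in its support. The \emph{region} of $\mu$ is
\[
T(\mu):=\{x\in V:\ \mu(N[x])\ge\gamma\}.
\]
If $\mu$ is cohesive, then $\mu(T(\mu))=1$.

\begin{observation}\label{obs:core}
From a distribution $\nu$ supported in some $N[x]$, one can compute a cohesive distribution $\core(\nu)$ with $\core(\nu)\le2\nu$ pointwise.
\end{observation}

\begin{proof}
Let $U$ be the support of $\nu$. While some $y\in U$ has $\nu(N[y]\cap U)<\frac1{2k}$, take the first such $y$ in a fixed order and delete $N[y]$ from $U$. The chosen vertices form an independent subset of $N[x]$, so there are at most $k$ steps. At the end $\nu(U)\ge\frac12$, and $\core(\nu):=\nu(\cdot\mid U)$ has both properties. \qed
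\end{proof}

The difficulty is to keep any vertex from lying in many regions. If $x$ lies in all of $T(\mu_1),\dots,T(\mu_R)$, we define
\[
\mathrm{mix}_x(\mu_1,\dots,\mu_R):=\core\Big(\frac1R\sum_{i=1}^R\mu_i(\cdot\mid N[x])\Big).
\]
Since $\mu_i(N[x])\ge\gamma$ for each $i$, we have the pointwise bound
\begin{equation}\label{eq:mix}
\mathrm{mix}_x(\mu_1,\dots,\mu_R)\le\frac{2}{\gamma}\cdot\frac1R\sum_{i=1}^R\mu_i .
\end{equation}
The mixture describes the place where the $R$ regions overlap, and the algorithm will give it priority over $\mu_1,\dots,\mu_R$. Regions of mixtures may overlap in turn. The next definition bounds how often this can be repeated.

\begin{definition}[Rich distribution]
Let $0\le\ell\le k+1$. A distribution $\mu$ is $\ell$-rich if, for every $X\subseteq V$ with $|X|\le k+1-\ell$,
\[
\mu\big(\{y:\ \alpha(N[y]\setminus N[X])<\ell\}\big)\le\delta_\ell .
\]
\end{definition}

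Every distribution is $0$-rich. No distribution is $(k+1)$-rich, because $\alpha(N[y])\le k$ for all $y$ and $\delta_{k+1}<1$.

\begin{lemma}[Mixing increases richness]\label{lem:rich}
Let $0\le \ell\le k$. Let $\mu_1,\dots,\mu_R$ be cohesive and $\ell$-rich, and suppose that $\mu_j(T(\mu_i))\le\gamma$ whenever $i<j$. If $x\in\bigcap_iT(\mu_i)$, then $\mathrm{mix}_x(\mu_1,\dots,\mu_R)$ is $(\ell+1)$-rich.
\end{lemma}

\begin{proof}
Call a vertex $w$ \emph{heavy} for $i$ if $\mu_i(N[w])\ge\frac1{4k^2}$. We first show that $w$ is heavy for at most $k$ indices. Suppose it is heavy for $i_1<\dots<i_{k+1}$. Choose $y_{k+1},y_k,\dots,y_1$, in this order, with
\[
y_a\in N[w]\setminus\Big(\bigcup_{b<a}T(\mu_{i_b})\ \cup\ \bigcup_{b>a}N[y_b]\Big).
\]
Each of the $k$ excluded sets has $\mu_{i_a}$-mass at most $\gamma$. For $b<a$ this is the hypothesis, and for $b>a$ it holds because $y_b\notin T(\mu_{i_a})$. Since $k\gamma<\frac1{4k^2}$, the choice is possible. The $y_a$ are then $k+1$ distinct, pairwise nonadjacent vertices of $N[w]$, a contradiction.

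Now fix $X$ with $|X|\le k-\ell$, and let
\[
B:=\{y:\ \alpha(N[y]\setminus N[X])<\ell+1\}.
\]
For all but at most $k^2$ indices $i$, no vertex of $X$ is heavy for $i$. Fix such an $i$. Then $\mu_i(N[X])\le\frac1{4k}$. By cohesion, $\mu_i(N[y]\setminus N[X])\ge\frac1{4k}$ for every $y$ in the support of $\mu_i$.

Draw $y$ and $u$ independently from $\mu_i$. The event that $y\in B$ and $u\in N[y]\setminus N[X]$ has probability at least $\mu_i(B)/(4k)$. On this event,
\begin{equation}\label{eq:blocked}
\alpha\big(N[y]\setminus N[X\cup\{u\}]\big)<\ell .
\end{equation}
Indeed, otherwise we could add $u$ to an independent $\ell$-subset of $N[y]\setminus N[X\cup\{u\}]$, contradicting $y\in B$. For each fixed $u$, the $\ell$-richness of $\mu_i$ says that \eqref{eq:blocked} has probability at most $\delta_\ell$. Hence $\mu_i(B)\le4k\delta_\ell$, and so $\mu_i(B\mid N[x])\le4k\delta_\ell/\gamma$.

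Averaging over all $i$ and applying Observation~\ref{obs:core}, the mixture gives $B$ mass at most $2(k^2/R+4k\delta_\ell/\gamma)=\delta_{\ell+1}$. \qed
\end{proof}

Algorithm~\ref{alg:regions} lists candidate distributions by richness and scans the richest first.

\begin{algorithm}
\caption{\texttt{Build-Regions}$(G)$}\label{alg:regions}
\textbf{Input:} A $(k+1)$-claw-free graph $G$\;
\textbf{Output:} A family $\cT$ of regions\;
$\cU_0\leftarrow$ all $\core(\nu)$, where $\nu$ is uniform on a nonempty set of at most $t$ vertices contained in some $N[x]$\;
\For{$\ell=0,\dots,k-1$}{
$\cU_{\ell+1}\leftarrow$ all $(\ell+1)$-rich distributions $\mathrm{mix}_x(\mu_1,\dots,\mu_R)$ with $\mu_1,\dots,\mu_R\in\cU_\ell$ and $x\in\bigcap_iT(\mu_i)$\;
}
$\cT\leftarrow\emptyset$\;
\For{$\ell=k,k-1,\dots,0$ \emph{(phase $\ell$)}}{
\For{$\mu\in\cU_\ell$}{
\If{$\mu(T)\le\eta_\ell$ for every $T\in\cT$}{$\cT\leftarrow\cT\cup\{T(\mu)\}$\;}
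}
}
\textbf{Return} $\cT$
\end{algorithm}

\begin{lemma}[Properties of \texttt{Build-Regions}]\label{lem:regions}
Algorithm~\ref{alg:regions} runs in polynomial time. With $M:=(k+1)R$, its output satisfies:
\begin{enumerate}
\item[(a)] $\alpha(T)\le k/\gamma$ for every $T\in\cT$;
\item[(b)] every vertex lies in at most $M$ regions;
\item[(c)] for every $v$, one can find in polynomial time a family $\cS(v)\subseteq\cT$ of at most $tM$ regions that covers $N[v]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\cU_0|\le(n+1)^t$ and $|\cU_{\ell+1}|\le n|\cU_\ell|^R$, so all lists have polynomial size. Each distribution in them has support of constant size and rational probabilities of constant bit length. Richness can be tested by enumeration in time $n^{O(k)}$. This proves the time bound.

Every member of $\cU_\ell$ is cohesive and $\ell$-rich. Moreover,
\begin{equation}\label{eq:maximal}
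\text{at the end of phase $\ell$, each $\mu\in\cU_\ell$ has $\mu(T)>\eta_\ell$ for some $T\in\cT$.}
\end{equation}
Either $\mu$ failed the test, or $T(\mu)$ was added and has mass $1$.

\smallskip\noindent\emph{(a)} If $I\subseteq T(\mu)$ is independent, then
\[
\gamma|I|\le\sum_{x\in I}\mu(N[x])=\mathbb E_{y\sim\mu}\,|N[y]\cap I|\le k .
\]

\noindent\emph{(b)} Suppose that $x$ lies in $R$ regions $T(\mu_1),\dots,T(\mu_R)$, added in this order during phase $\ell$. For $i<j$, the test gives $\mu_j(T(\mu_i))\le\eta_\ell\le\gamma$. By Lemma~\ref{lem:rich}, $\mu':=\mathrm{mix}_x(\mu_1,\dots,\mu_R)$ is $(\ell+1)$-rich. This is impossible for $\ell=k$, so $\ell<k$ and $\mu'\in\cU_{\ell+1}$.

By \eqref{eq:maximal}, some region $T$ present before phase $\ell$ has $\mu'(T)>\eta_{\ell+1}$. But each $\mu_i$ passed the test against $T$, so \eqref{eq:mix} gives $\mu'(T)\le2\eta_\ell/\gamma=\eta_{\ell+1}$, a contradiction. Thus each of the $k+1$ phases adds fewer than $R$ regions containing $x$.

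\smallskip\noindent\emph{(c)} Point masses belong to $\cU_0$, so by \eqref{eq:maximal} every vertex lies in a region. Greedily choose a maximal set $Y\subseteq N[v]$ with no two members in a common region. Let $\cS(v)$ consist of the regions that meet $Y$. These cover $N[v]$ by maximality.

Suppose that $|Y|\ge t$, and let $\nu$ be uniform on $t$ members of $Y$. Then $\core(\nu)\in\cU_0$ gives each region mass at most $2/t\le\eta_0$, contradicting \eqref{eq:maximal}. So $|Y|<t$, and $|\cS(v)|\le tM$ by (b). \qed
\end{proof}

\subsection{From Regions to Labels}

\begin{proof}[Theorem~\ref{thm:labels}]
Let $L(v)$ consist of the unordered pairs $\{T,T'\}$ of regions with $v\in T$ and $T'\in\cS(v)$, where $T=T'$ is allowed. There are at most $tM^2$ such pairs.

If $u\in N[v]$, choose $T\in\cS(u)$ containing $v$ and $T'\in\cS(v)$ containing $u$. Then $\{T,T'\}\in L(u)\cap L(v)$, which proves (L1). A vertex with label $\{T,T'\}$ lies in $T\cup T'$, and $\alpha(T\cup T')\le2k/\gamma$. This proves (L2) with $C:=\max(tM^2,2k/\gamma)$. \qed
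\end{proof}

\section{Approximation: \prob{}}\label{sec:approx}

We now define a class of improvements that can be found in polynomial time. We then show that this class is large enough to give Theorem~\ref{thm:main}.

\subsection{The Algorithm}

Given an independent set $A$, we treat its vertices as additional labels. For $X\subseteq V\setminus A$, let
\[
L_A(X):=N_A(X)\cup\bigcup_{v\in X}L(v).
\]
Put $K:=C+k$. Each vertex outside $A$ now has at most $K$ labels, and each label occurs on at most $K$ vertices of an independent set.

\begin{definition}[Chain improvement]
An improvement $X$ for $A$ is a $(b,m)$-chain if it has a partition into possibly empty blocks $X_0,X_1,\dots,X_m$ of size at most $b$, such that
\[
L_A(X_i)\cap L_A(X_j)=\emptyset\qquad\text{whenever } i,j\ge1 \text{ and } |i-j|\ge2 .
\]
\end{definition}

Among $X_1,\dots,X_m$ all interactions are short, in the sense that they join consecutive blocks. We can check these directly in $G$. Every long interaction involves $X_0$, which has constant size and can be enumerated. It plays the part of the long hyperedges in the \texttt{Depth-$k$ Greedy} algorithm of \cite{PSST20}.

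\begin{lemma}[Finding chains]\label{lem:find}
Let $b$ be a constant and $m=O(\log n)$. There is a deterministic polynomial-time procedure \texttt{Find-Chain} that returns an improvement for $A$ or reports failure. It does not fail if $A$ has a $(b,m)$-chain improvement.
\end{lemma}

\noindent The proof is by color coding and appears in Appendix~\ref{pf:find}. Algorithm~\ref{alg:search} applies the procedure until it fails. The constant $b$ is the one in Lemma~\ref{lem:exist} below.

\begin{algorithm}
\caption{\texttt{Chain-Search}$(G,\epsilon)$}\label{alg:search}
\textbf{Input:} A $(k+1)$-claw-free graph $G$, accuracy $\epsilon$\;
\textbf{Output:} An independent set $A$\;
Compute the labels of Theorem~\ref{thm:labels}\;
$b\leftarrow b(k,\epsilon)$, \ $m\leftarrow\lceil4\log n\rceil+10$, \ $A\leftarrow\emptyset$\;
\While{\texttt{Find-Chain} returns an improvement $X$ for $A$}{
$A\leftarrow(A\setminus N_A(X))\cup X$\;
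}
\textbf{Return} $A$
\end{algorithm}

\subsection{Randomized Batching}

Let $O$ be an optimal solution. A vertex of $O$ with two neighbors in $A$ can be viewed as an edge joining those neighbors. A set of such edges is an improvement if it has more edges than endpoints. When $A$ is too small, the argument of \cite{CGM13} produces a multigraph of this kind with at least $1+\epsilon$ edges per vertex.

The obstacle is that two vertices of $O$ may share a label although they are not adjacent. We call such a pair \emph{linked}. By (L2), each edge has a bounded number of links. We cannot delete edges until no links remain, since this could destroy the surplus of $\epsilon$.

We therefore first contract clusters of radius $O(r)$, which makes the density exponential in $r$. We then place the clusters in $d=O(r)$ random batches. An edge survives inside a batch, free of long links, with probability at least $\frac1{2d}$. The gain in density pays for this loss.

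\begin{theorem}[Batching removes long links]\label{thm:batch}
For all $k,\lambda\ge1$ and $\epsilon>0$ there is a constant $s$ with the following property. Let $H$ be a loopless multigraph with $n_H\ge1$ vertices, at least $(1+\epsilon)n_H$ edges, and maximum degree at most $k$. Suppose that ``linked'' is a symmetric, reflexive relation under which each edge is linked to at most $\lambda$ edges. Then there are edge sets $F_0,F_1,\dots,F_m$ of size at most $s$, with $m\le4\log n_H+10$, such that:
\begin{enumerate}
\item $F:=\bigcup_{i}F_i$ has more edges than endpoints;
\item if $i,j\ge1$ and $|i-j|\ge2$, then no edge of $F_i$ is linked to an edge of $F_j$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may take $k$ and $\lambda$ to be integers. Choose an integer $r\ge1$ so that $d:=4\lambda(4r+1)$ satisfies $(1+\epsilon/k)^r\ge4d/\epsilon$. Put $s_0:=(k+1)^{2r}$ and $s:=\max(s_0+1,\,6(4r+1))$. A ball of radius at most $2r$ in $H$ has at most $s_0$ vertices.

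If a vertex set $S$ with $|S|\le s_0$ spans more than $|S|$ edges, take $|S|+1$ of them as $F_0$ and let $m=0$. From now on, assume that
\begin{equation}\label{eq:sparse}
\text{every vertex set $S$ with $|S|\le s_0$ spans at most $|S|$ edges.}
\end{equation}

\noindent\emph{Step 1: Clusters.} Let $W$ be a minimal nonempty vertex set that spans at least $(1+\epsilon)|W|$ edges, and work in $H[W]$. By minimality, each $S\subseteq W$ is incident with at least $(1+\epsilon)|S|$ edges. If $|S|\le s_0$, then at least $\epsilon|S|$ of these leave $S$ by \eqref{eq:sparse}, so $S$ has at least $\epsilon|S|/k$ outside neighbors. Every ball of radius $r$ therefore has at least $(1+\epsilon/k)^r\ge4d/\epsilon$ vertices.

Choose a maximal set of \emph{centers} at pairwise distance greater than $2r$. Their balls of radius $r$ are disjoint, so their number $c$ satisfies $c\le\epsilon|W|/(4d)$. A breadth-first search from all centers partitions $W$ into $c$ rooted trees of depth at most $2r$, which we call \emph{clusters}.

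By \eqref{eq:sparse}, at most $|W|$ edges lie within clusters. So at least $\epsilon|W|$ edges are \emph{crossing}, meaning that they join two different clusters. For a crossing edge $e$, let $P_e$ consist of $e$ and the tree paths from its two ends to their centers. Then $|P_e|\le4r+1$.

\smallskip\noindent\emph{Step 2: Batches.} A cluster \emph{threatens} a crossing edge $e$ if it contains neither end of $e$, but contains an end of an edge linked to some edge of $P_e$. At most $2\lambda(4r+1)=d/2$ clusters threaten $e$.

Assign each cluster independently and uniformly to one of $d$ batches. Say that $e$ \emph{survives} if its two clusters are in the same batch and no cluster that threatens $e$ is in that batch. By a union bound,
\[
\mathbb P[e\text{ survives}]\ge\frac1d\Big(1-\frac{d/2}{d}\Big)=\frac1{2d}.
\]
The expected number of survivors is thus at least $\epsilon|W|/(2d)\ge2c$. Hence, for some assignment, some nonempty batch contains at least twice as many surviving edges as clusters.

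\smallskip\noindent\emph{Step 3: The chain.} Regard the clusters of this batch as the vertices of a loopless multigraph whose edges are the survivors. By Lemma~\ref{lem:dense} in Appendix~\ref{app:background}, it has a connected subgraph $J$ of minimum degree at least $2$ with
\[
|E(J)|=|V(J)|+1\le4\log n_H+10 .
\]
Since $\sum_v(\deg_J(v)-2)=2$, all vertices of $J$ have degree $2$, except for one of degree $4$ or two of degree $3$. Let $E_0$ be the set of at most six edges at these exceptional vertices. As $J$ is connected, its other edges form vertex-disjoint paths. List them path by path as $e_1,\dots,e_m$, so that $e_i$ and $e_j$ share no cluster when $|i-j|\ge2$. Define
\[
F_0:=\bigcup_{e\in E_0}P_e,\qquad F_i:=P_{e_i}\quad(1\le i\le m).
\]
Each of these sets has at most $s$ edges.

Within each cluster of $J$, the endpoints of $F$ and the noncrossing edges of $F$ form a tree containing the center. So the number of edges of $F$ minus the number of its endpoints is $|E(J)|-|V(J)|=1$. This is the first claim.

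For the second, let $i,j\ge1$ with $|i-j|\ge2$. If an edge of $P_{e_j}$ were linked to an edge of $P_{e_i}$, then a cluster of $e_j$ would threaten $e_i$. That cluster is in the same batch as $e_i$, so $e_i$ would not have survived. \qed
\end{proof}

The random batches are used only to prove that $F$ exists. The algorithm does not construct them.

\subsection{The Approximation Ratio}

\begin{lemma}[Chains exist]\label{lem:exist}
There is a constant $b=b(k,\epsilon)$ such that every independent set $A$ with $\alpha(V)>(\frac{k+1}{3}+\epsilon)|A|$ has a $(b,\lceil4\log n\rceil+10)$-chain improvement.
\end{lemma}

To prove this, we peel off the vertices of $O$ that have a single neighbor in $A$, for a bounded number of rounds. A degree count then yields the multigraph to which Theorem~\ref{thm:batch} applies. The full proof is in Appendix~\ref{pf:exist}.

\begin{proof}[Theorem~\ref{thm:main}]
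Each iteration of Algorithm~\ref{alg:search} enlarges $A$, so there are at most $n$ iterations. By Theorem~\ref{thm:labels} and Lemma~\ref{lem:find}, the total time is polynomial. The final set $A$ has no $(b,m)$-chain improvement, so Lemma~\ref{lem:exist} gives $\alpha(V)\le(\frac{k+1}3+\epsilon)|A|$. \qed
\end{proof}

\subsection{Temporal Matching}

A temporal hypergraph of rank $p$ is a list of pairs $(e,\tau)$, where $e$ is a nonempty set of at most $p$ users and $\tau$ is an integer time. A \emph{$\Delta$-temporal matching} is a sublist in which any two pairs with a common user have times at least $\Delta$ apart. In other words, a matched user becomes available again after $\Delta$ steps. The case $p=2$ is the problem of \cite{MMNZZ23}.

\begin{corollary}\label{cor:temporal}
For fixed $p\ge2$ and $\epsilon>0$, maximum $\Delta$-temporal matching in rank $p$ has a polynomial-time $(\frac{2p+1}{3}+\epsilon)$-approximation, even when $\Delta\ge1$ is part of the input. For temporal graphs the ratio is $\frac53+\epsilon$.
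\end{corollary}

\begin{proof}
Join two pairs if they cannot both be chosen, and fix a pair $(e,\tau)$. For each user $v\in e$, the pairs containing $v$ with time in $(\tau-\Delta,\tau]$ form a clique. So do those with time in $[\tau,\tau+\Delta)$. These at most $2p$ cliques cover the closed neighborhood of $(e,\tau)$, and Theorem~\ref{thm:main} applies with $k=2p$. \qed
\end{proof}

\section{Conclusions}\label{sec:conclusion}

We have shown that \prob{} has a polynomial-time $(\frac{k+1}3+\epsilon)$-approximation. A representation of the vertices as small sets is therefore unnecessary for this ratio. A coarse representation can be computed from the graph, and randomized batching shows that its errors can be avoided.

Three questions remain. The first is where the approximation threshold lies between our ratio and the conditional lower bound $\frac k4-o(k)$ of \cite{LM24}. The second is whether labels and batching give a polynomial-time ratio below $\frac k2$ for weighted graphs. The third is whether the constant in Theorem~\ref{thm:labels} can be made polynomial in $k$, with a correspondingly faster construction.

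\appendix

\section{Appendix: Background}\label{app:background}

The following fact is the only result that our proofs take from the literature without proof.

\begin{fact}[Perfect hash families \cite{AYZ95,NSS95}]\label{fact:hash}
Given a finite set $U$ and an integer $q\ge1$, one can deterministically construct, in time $2^{O(q)}|U|^{O(1)}$, a family of maps $U\to\{1,\dots,q\}$ such that every subset of $U$ of size at most $q$ is mapped injectively by some member of the family.
\end{fact}

The next statement is a version of a lemma of Berman and F\"urer \cite{BF94}. We include a proof of the form that we use.

\begin{lemma}[Small subgraphs with surplus]\label{lem:dense}
A loopless multigraph with $n'\ge1$ vertices and at least $2n'$ edges has a connected subgraph $J$ of minimum degree at least $2$ with $|E(J)|=|V(J)|+1\le4\log n'+10$.
\end{lemma}

\begin{proof}
Repeatedly delete a vertex of degree at most $2$. There are always at least twice as many edges as vertices, so the graph never shrinks to one vertex. We end with a nonempty subgraph of minimum degree at least $3$. Take a breadth-first search tree of one of its components, and put $h:=\lfloor\log n'\rfloor+2$.

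We claim that at least two non-tree edges have an end at depth less than $h$. Suppose there is at most one such edge $f$. If $f$ meets the root, then the root has at least two children, and only one of their subtrees contains an end of $f$. Otherwise the root has at least three children, and at most two of their subtrees contain an end of $f$. In both cases some child's subtree avoids $f$. Every vertex of that subtree at depth less than $h$ has at least two children. This gives at least $2^{h-1}>n'$ vertices at depth $h$, a contradiction.

Take two such edges, together with the tree paths from their ends to the root. This subgraph is connected, has at most $4h+2$ edges, and has exactly one more edge than it has vertices. Repeatedly deleting vertices of degree $1$ preserves these properties and yields $J$. \qed
\end{proof}

\section{Appendix: Proofs for the Approximation Algorithm}

\subsection{Proof of Lemma~\ref{lem:find}}\label{pf:find}

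Apply Fact~\ref{fact:hash} to the set of all labels, including the vertices of $A$, with $q:=Kbm$. There are $O(n)$ labels and $q=O(\log n)$, so the family has polynomial size. Enumerate all maps $\chi$ in the family and all independent sets $X_0\subseteq V\setminus A$ with $|X_0|\le b$.

For each choice, build an acyclic digraph. Its nodes are the triples $(i,Y,S)$ with $0\le i\le m$, $Y\subseteq V\setminus A$, $|Y|\le b$ and $S\subseteq\{1,\dots,q\}$. Here $Y$ is the current block, and $S$ holds the colors of the earlier blocks other than $X_0$. There is an arc
\[
(i,Y,S)\ \longrightarrow\ \big(i+1,\ Y',\ S\cup\chi(L_A(Y))\big)
\]
whenever the following conditions hold:
\begin{enumerate}
\item $Y'$ is disjoint from $X_0\cup Y$;
\item $X_0\cup Y\cup Y'$ is independent;
\item $\chi(L_A(Y'))\cap S=\emptyset$.
\end{enumerate}
The arc has reward $|Y'|-|N_A(Y')\setminus N_A(X_0\cup Y)|$. The \emph{value} of a path from $(0,\emptyset,\emptyset)$ to layer $m$ is $\gain(X_0)$ plus the total reward of its arcs.

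The digraph has polynomial size, so a path of maximum value can be computed in polynomial time. If some choice of $\chi$ and $X_0$ gives a path of positive value, with blocks $X_1,\dots,X_m$, return $X:=\bigcup_{i=0}^mX_i$. Otherwise report failure.

\smallskip\noindent\emph{The output is an improvement.} By conditions 1 and 2, each block is independent. Moreover, two blocks are disjoint and have no edge between them if they are consecutive or if one of them is $X_0$. For $i\ge1$ and $j\ge i+2$, condition 3 gives $L_A(X_i)\cap L_A(X_j)=\emptyset$. By (L1), these blocks too are disjoint and have no edge between them. So $X$ is independent and $|X|=\sum_i|X_i|$.

Each vertex of $N_A(X)$ is subtracted in the value at least once, namely at the first block adjacent to it. Hence $\gain(X)$ is at least the value, which is positive.

\smallskip\noindent\emph{The procedure succeeds if a chain exists.} Let $X_0,\dots,X_m$ be the blocks of a $(b,m)$-chain improvement $X$. The blocks $X_1,\dots,X_m$ carry at most $q$ labels in total, so some $\chi$ is injective on those labels. For this $\chi$ and $X_0$, the blocks define a path.

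A vertex of $N_A(X)\setminus N_A(X_0)$ is a label, so it is adjacent to just one block or to two consecutive blocks. It is therefore subtracted exactly once. The same is true of each vertex of $N_A(X_0)$. The path has value $\gain(X)>0$. \qed

\subsection{Proof of Lemma~\ref{lem:exist}}\label{pf:exist}

Steps 1 and 2 follow the approach of \cite{CGM13}. Step 3 applies Theorem~\ref{thm:batch}.

Let $O$ be a maximum independent set. Put $A_0:=A\setminus O$, $O_0:=O\setminus A$ and $a:=|A_0|$. Since $\frac{k+1}3\ge1$, removing the common vertices preserves the hypothesis:
\[
|O_0|>\Big(\frac{k+1}3+\epsilon\Big)a .
\]
We have $N_A(O_0)\subseteq A_0$, and the bipartite graph $G[A_0\cup O_0]$ has maximum degree at most $k$.

\smallskip\noindent\emph{Step 1: Peeling.} For $i=0,1,\dots$, let $D_i$ be the set of $v\in A_i$ for which some $o\in O_i$ has $v$ as its only neighbor in $A_i$. For each $v\in D_i$, choose one such $o$ and call it the \emph{partner} $\pi(v)$. Different vertices have different partners. Put
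\[
A_{i+1}:=A_i\setminus D_i,\qquad O_{i+1}:=O_i\setminus\pi(D_i).
\]
Let $g:=\lceil k/\epsilon\rceil$. The sets $D_0,\dots,D_{g-1}$ are disjoint, so we can fix $j<g$ with $|D_j|\le\epsilon a/k$.

For $o\in O_j$, let $Z(o)$ be the smallest set that contains $o$ and that, with each member $w$, contains $\pi(v)$ for every neighbor $v$ of $w$ in $A_0\setminus A_j$. If $v\in D_i$, then all neighbors of $\pi(v)$ in $A_0$ other than $v$ were removed before round $i$. Hence every member of $Z(o)$ is within distance $2g$ of $o$ in $G[A_0\cup O_0]$. With $z:=(k+1)^{2g}$, it follows that $|Z(o)|\le z$ and that each vertex lies in at most $z$ of the sets $Z(o)$.

For $F\subseteq O_j$, let $Z(F):=\bigcup_{o\in F}Z(o)$. This is a subset of $O_0$, so it is independent. Its members outside $F$ are partners from rounds before $j$, and these have no neighbor in $A_j$. Each $v\in N_A(Z(F))\setminus A_j$ has its own partner in $Z(F)\setminus F$. Therefore
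\begin{equation}\label{eq:closure}
\gain(Z(F))\ge|F|-|N_A(F)\cap A_j| .
\end{equation}
If some $o\in O_j$ has no neighbor in $A_j$, then $Z(o)$ is an improvement of size at most $z$. It is a chain with $X_0=Z(o)$ and all other blocks empty, since we will choose $b\ge z$. So assume that there is no such $o$.

\smallskip\noindent\emph{Step 2: Counting.} Let $n_1$ and $n_2$ be the numbers of vertices of $O_j$ with exactly one and exactly two neighbors in $A_j$. Each vertex of the first kind is adjacent to $D_j$, so $n_1\le k|D_j|\le\epsilon a$. Peeling removes equally many vertices from both sides, so
\[
|O_j|=|O_0|-a+|A_j|>\frac{k+1}3|A_j|+\epsilon a .
\]
Counting the edges between $A_j$ and $O_j$ gives $k|A_j|\ge3|O_j|-2n_1-n_2$. Thus
\[
n_2\ge3|O_j|-k|A_j|-2n_1>|A_j|+\epsilon a\ge(1+\epsilon)|A_j| .
\]
In particular $n_2>0$, so $A_j\neq\emptyset$. Let $H$ be the multigraph on $A_j$ in which each of these $n_2$ vertices is an edge joining its two neighbors. It is loopless and has maximum degree at most $k$.

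\smallskip\noindent\emph{Step 3: Batching.} Call two edges $o,o'$ of $H$ linked if $L_A(Z(o))\cap L_A(Z(o'))\ne\emptyset$. This relation is symmetric and reflexive. The set $Z(o)$ carries at most $zK$ labels. Each label occurs on at most $K$ vertices of $O_0$, and each of these lies in at most $z$ sets $Z(o')$. So every edge is linked to at most $\lambda:=z^2K^2$ edges.

Apply Theorem~\ref{thm:batch} to obtain $s$ and $F_0,\dots,F_m$, with union $F$ and $m\le4\log n+10$. Set $b:=sz$, which depends only on $k$ and $\epsilon$. By \eqref{eq:closure} and the first conclusion of the theorem, $X:=Z(F)$ is an improvement. Partition it into the blocks
\[
X_i:=Z(F_i)\setminus\bigcup_{i'<i}Z(F_{i'})\qquad(0\le i\le m),
\]
each of size at most $b$. By the second conclusion, $L_A(X_i)\cap L_A(X_{i'})=\emptyset$ whenever $i,i'\ge1$ and $|i-i'|\ge2$. After appending empty blocks, $X$ is a $(b,\lceil4\log n\rceil+10)$-chain improvement. \qed

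\end{document}
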